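\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\N{\mathbb N}\def\T{\mathbb T}
\def\ba{\mathbf a}\def\bn{\mathbf n}\def\bu{\mathbf u}\def\bw{\mathbf w}
\def\bx{\mathbf x}\def\by{\mathbf y}\def\bz{\mathbf z}\def\bX{\mathbf X}\def\bY{\mathbf Y}
\def\balp{\boldsymbol\alpha}\def\bbet{\boldsymbol\beta}
\def\bxi{\boldsymbol\xi}\def\btet{\boldsymbol\theta}
\def\eps{\varepsilon}\def\le{\leqslant}\def\ge{\geqslant}\def\d{\,{\rm d}}
\def\Ht#1{\langle #1\rangle}
\DeclareMathOperator{\mes}{mes}\DeclareMathOperator{\rank}{rank}\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Additive equations of odd degree]{Additive equations of odd degree:\\ few variables and small solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
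\begin{abstract}
We consider $r$ additive equations of odd degree $k$ in $s$ variables, with arbitrary integral coefficients. For large $k$, and uniformly in $r$, a non-trivial integral solution exists once $s>(1/\log 2+\eps)rk\log k$. The constant is best possible. When $s\ge 200k^3r$ and the coefficients are at most $H$, there is a solution of size $O(H^{200k^2r/s})$, and $r/s$ is the true order of the exponent.
\end{abstract}
\maketitle

\section{Introduction}
A system of homogeneous linear equations has a non-trivial integral solution as soon as there are more variables than equations, and Siegel's lemma shows that a small solution exists when there are many more. Additive equations of odd degree behave qualitatively in the same way, by theorems of Davenport and Lewis and of Schmidt. The quantitative problems are harder, because arbitrary coefficients need satisfy none of the rank and size conditions on which the circle method depends. In this paper we determine the asymptotically best bound for the number of variables, and the rate at which the exponent in the bound for the least solution tends to zero.

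Throughout, $k\ge 3$ is odd. Given $\ba_1,\ldots,\ba_s\in\Z^r$, we consider the $r$ equations
\begin{equation}\label{1.1}
\ba_1x_1^k+\ldots+\ba_sx_s^k=\mathbf 0.
\end{equation}
Let $\phi(r,k)$ be the least $s$ for which every such system has a solution $\bx\in\Z^s\setminus\{\mathbf 0\}$.

\begin{theorem}\label{t1}
One has $\phi(r,k)\ll rk\log k$, with an absolute implicit constant. Moreover, for each $\eps>0$ there is a number $k_0(\eps)$ such that, for all odd $k\ge k_0(\eps)$ and all $r\ge 1$,
\[
\phi(r,k)\le \Bigl(\frac1{\log 2}+\eps\Bigr)rk\log k.
\]
\end{theorem}

An example going back to Chowla and Shimura \cite{CS} shows that the constant cannot be reduced, whatever the value of $r$. Suppose that $p=2k+1$ is prime, as happens for infinitely many odd $k$, and put $l=\lfloor\log_2p\rfloor$. The $k$-th powers modulo $p$ are $0$ and $\pm1$, so the form
\[
\sum_{i=0}^{k-1}p^i\sum_{j=0}^{l-1}2^jx_{ij}^k
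\]
has no non-trivial zero in $\Q_p$. By taking $r$ copies in disjoint sets of variables, we see that $\phi(r,k)>rkl>rk\log k/\log 2$.

Davenport and Lewis \cite{DL} proved that $\phi(r,k)\le 9r^2k\log(3rk)$. In the $p$-adic problem, Low, Pitman and Wolff \cite{LPW} replaced the dependence on $r$ by $r\log r$, at the cost of a higher power of $k$. Br\"udern and Cook \cite{BC} brought smooth numbers to bear on systems satisfying rank and local solubility conditions. For a single equation, the sharp $p$-adic constant $1/\log 2$ is due to Tiet\"av\"ainen \cite{Tie}. We know of no earlier bound for $\phi(r,k)$ that is linear in $r$. Theorem \ref{t1} shows in particular that, for large odd $k$, the condition $s>rk^2$ of Artin's $p$-adic conjecture guarantees a solution in rational integers.

We deduce Theorem \ref{t1} from a comparison with the local problem. Let $\gamma(k)$ be the supremum of $s/r$ over all primes $p$ and all systems (\ref{1.1}) with coefficients in $\Q_p$ that have only the trivial solution in $\Q_p$. Let $t(k)$ be the least even integer $t$ with the following property: for each $\eps>0$ there are sets $\mathscr A(P)\subseteq[1,P]\cap\Z$, with $\gg P$ elements when $P$ is large, such that
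\begin{equation}\label{1.2}
\int_0^1\Bigl|\sum_{y\in\mathscr A(P)}e(\theta y^k)\Bigr|^t\d\theta\ll P^{t-k+\eps}.
\end{equation}

\begin{theorem}\label{t2}
The system $(\ref{1.1})$ has a non-trivial integral solution whenever $s>r\max\{\gamma(k),\,t(k)+2k+1\}$.
\end{theorem}

Our second problem concerns the size of the solution. Write $|\bx|=\max|x_i|$ and $\bx^k=(x_1^k,\ldots,x_s^k)$.

\begin{theorem}\label{t3}
Let $r\ge0$ and $s>100k^3r$, with $s\ge1$. Let $\Lambda\subseteq\Z^s$ be a lattice of rank $s-r$ and determinant $D$. Then there exists $\bx\in\Z^s\setminus\{\mathbf 0\}$ with
\[
\bx^k\in\Lambda\quad\text{and}\quad|\bx|\ll_{k,s}D^{100k^2/(s-100k^3r)}.
\]
\end{theorem}

If the coefficients in (\ref{1.1}) have modulus at most $H$, then the solutions of the associated linear system form a lattice of corank at most $r$ and determinant $O(H^r)$. Let $\beta_k(r,s)$ be the infimum of the numbers $\beta$ such that (\ref{1.1}) always has a non-trivial solution with $|\bx|\ll_{k,s}H^\beta$.

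\begin{theorem}\label{t4}
When $s\ge200k^3r$, one has $r/s\le\beta_k(r,s)\le200k^2r/s$.
\end{theorem}

The upper bound follows from Theorem \ref{t3}. For the lower bound, note that a given $\bx\ne\mathbf 0$ solves at most $(2H+1)^{r(s-1)}$ of the $(2H+1)^{rs}$ systems. Hence some system has no non-trivial solution with $|\bx|\le X$ whenever $(2X+1)^s<(2H+1)^r$.

Following work of Birch \cite{Bir}, Schmidt \cite{Sch1} proved that $\beta_k(1,s)\to0$ as $s\to\infty$. This is the basis of his theorem \cite{Sch2} on real forms of odd degree; see also Baker \cite{Bak}. Br\"udern and Dietmann \cite{BD} obtained an exponent of order $1/s$ for almost all locally soluble single equations. Theorem \ref{t4} gives this order for every equation and every system. We do not determine how $s\beta_k(r,s)/r$ depends on $k$.

Both problems are approached through measures on the $p$-adic $k$-th powers whose Fourier coefficients are non-negative. The device of favouring highly divisible integers for such a purpose is familiar from work of Kamae and Mend\`es France \cite{KM}. To prove Theorem \ref{t3}, we first rescale or discard those variables in which the lattice is abnormally concentrated. This step is akin to the $p$-normalisation of \cite{DL} and the descent in \cite{Sch1}, but treats all moduli at once. We then show that few denominators can occur on the major arcs. The lemma on sums of rationals used here is a relative of an estimate of Bloom and Maynard \cite{BM}.

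We write $e(z)=e^{2\pi iz}$ and $\T=\R/\Z$, and compact groups carry their Haar probability measures. Statements involving $\eps$ hold for every $\eps>0$. Implicit constants may depend on $k$, $s$ and $\eps$, and in \S4 on the coefficients as well. In \S\S5--8 they are independent of the lattice.

\section{Preliminary considerations}
We require four results from the literature.

\begin{enumerate}
\item[(A)] (Edmonds \cite{Edm}.) Let $l\in\N$. A finite family of vectors spanning a space contains $l$ disjoint bases if, for every subspace $E$, at least $l\operatorname{codim}E$ of its members lie outside $E$. The use of this result for additive equations originates in \cite{LPW}.
\item[(B)] (\cite[Theorem 5]{Bou}, a consequence of \cite{BDG}.) If $(b,q)=1$ and $|\theta-b/q|\le q^{-2}$, then
\[
\sum_{1\le y\le N}e(\theta y^k)\ll N^{1+\eps}(q^{-1}+N^{-1}+qN^{-k})^{1/(k(k-1))}.
\]
\item[(C)] (Bourgain, Glibichuk and Konyagin \cite{BGK}.) For each $\eps>0$ there is a $\tau>0$ with the following property. If $p$ is large, $p\nmid b$, and $G$ is a subgroup of $\mathbb F_p^\times$ with $|G|>p^\eps$, then $|\sum_{x\in G}e(bx/p)|\le|G|p^{-\tau}$.
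\item[(D)] (Br\"udern and Wooley \cite{BW}.) One has $t(k)\le k\log k+O(k)$, with an absolute implicit constant.
\end{enumerate}
In (D) one takes $\mathscr A(P)$ to be the set of $P^\eta$-smooth numbers up to $P$, with $\eta$ small. The minor arc exponent $\Delta_t^*$ of \cite[\S5]{BW} is negative for an even $t\le k\log k+O(k)$, and (\ref{1.2}) then follows from \cite[Theorems 4.2 and 5.3]{BW}. For bounded $k$, Hua's lemma suffices.

When $\xi\in\Q/\Z$, let $\Ht\xi$ be the least $m\in\N$ with $m^k\xi=0$. If $\xi$ has denominator $q$, then $\Ht\xi\mid q\mid\Ht\xi^k$, and we put
\[
h(\xi)=q^{-1}\sum_{x=1}^qe(\xi x^k).
\]
The functions $h$ and $\Ht\cdot$ are multiplicative with respect to the decomposition $\xi=\sum_p\xi_p$ into components of prime power order. We identify the $p$-primary part of $\Q/\Z$ with $\Q_p/\Z_p$.

For $\xi\in\Q_p/\Z_p$, let $h^*(\xi)$ be the mean of $e(\xi y^k)$ over $y\in\Z_p^\times$. This is real because $k$ is odd. If $p^a\|k$, then the $k$-th powers of units contain $1+p^{a+1}\Z_p$, and so $h^*(\xi)=0$ when the order of $\xi$ exceeds $p^{a+1}$. In particular, $h^*(\xi)=0$ when $\Ht\xi\ge p^2$. Put $\eta_p=\max_{\xi\ne0}|h^*(\xi)|$. For $p\nmid k$, only points of order $p$ are relevant, and $h^*$ is then a mean over a subgroup of $\mathbb F_p^\times$ with at least $(p-1)/k$ elements. The classical bound for Gauss sums gives
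\[
\eta_p\le2k/\sqrt p,
\]
an inequality that is trivial when $p\mid k$.

For $0<\rho<1$, let $\nu_{p,\rho}$ be the distribution of $x=p^jy$, where $j\ge0$ has probability $(1-\rho)\rho^j$ and $y$ is independent of $j$ and uniform in $\Z_p^\times$. Thus $\nu_{p,1/p}$ is Haar measure on $\Z_p$. Write
\[
g_{p,\rho}(\xi)=\int e(\xi x^k)\d\nu_{p,\rho}(x)\quad\text{and}\quad\rho_p=\min\{1/2,\,2k/\sqrt p\}.
\]
By considering the cases $p\le(2k)^4$ and $p>(2k)^4$, one finds that
\begin{equation}\label{2.1}
1/p\le\rho_p\le p^{-1/(4\log_2(2k))}\le p^{-1/(4k)}.
\end{equation}

\begin{lemma}\label{l2.1}
If $\rho\ge\min\{1/2,\eta_p\}$, and in particular if $\rho=\rho_p$, then $g_{p,\rho}$ is non-negative. If $\rho\le\rho_p$ and $\Ht\xi=p^v>1$, then $|g_{p,\rho}(\xi)|\le2\rho_p^v$.
\end{lemma}

\begin{proof}
Suppose that $\Ht\xi=p^v>1$. The values $j\le v-2$ contribute nothing to $g_{p,\rho}(\xi)$, and those with $j\ge v$ contribute $\rho^v$. Hence
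\[
g_{p,\rho}(\xi)=\rho^{v-1}\bigl(\rho+(1-\rho)h^*(p^{k(v-1)}\xi)\bigr).
\]
Both assertions follow, since $\eta_p\le\min\{1,2k/\sqrt p\}$.
\end{proof}

\section{Local solubility}
Non-negativity allows us to dispense with any discussion of singular solutions modulo $p$.

\begin{lemma}\label{l3.1}
Suppose that $g_{p,\rho}$ is non-negative. Then every system $(\ref{1.1})$ over $\Q_p$ with $s>rk\log p/\log(1/\rho)$ has a non-trivial solution in $\Q_p$.
\end{lemma}

\begin{proof}
We may suppose that the coefficients lie in $\Z_p$. Choose $x_1,\ldots,x_s$ independently with distribution $\nu_{p,\rho}$. The probability that (\ref{1.1}) holds modulo $p^n$ is
\[
p^{-nr}\sum_{\bxi\in(p^{-n}\Z/\Z)^r}\ \prod_{j=1}^sg_{p,\rho}(\ba_j\cdot\bxi)\ge p^{-nr}.
\]
Suppose that there is no non-trivial solution. By compactness, there is then an $n_0$ for which no primitive vector satisfies (\ref{1.1}) modulo $p^{n_0}$. Any solution modulo $p^{kl+n_0}$ therefore has all its coordinates divisible by $p^l$, an event of probability $\rho^{ls}$. Thus $p^{-(kl+n_0)r}\le\rho^{ls}$ for every $l$. Letting $l\to\infty$, we obtain $s\log(1/\rho)\le rk\log p$.
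\end{proof}

\begin{lemma}\label{l3.2}
One has $\gamma(k)\le4k\log_2(2k)$. Also, $\gamma(k)\le(1+o(1))k\log_2k$ as $k\to\infty$.
\end{lemma}

\begin{proof}
The first bound follows from Lemma \ref{l3.1} with $\rho=\rho_p$, in view of (\ref{2.1}). For the second, fix $\eps\in(0,1)$ and let $k$ be large. When $p\le k^{1+\eps}$, take $\rho=1/2$, so that $s>(1+\eps)rk\log_2k$ suffices. When $p>k^{1+\eps}$, the group of $k$-th powers in $\mathbb F_p^\times$ has more than $p^{\eps/2}$ elements. Then (C) gives $\eta_p\le p^{-\tau}$ with $\tau=\tau(\eps)>0$, and the choice $\rho=p^{-\tau}$ shows that $s>rk/\tau$ suffices.
\end{proof}

\section{Integral solubility}
In this section we prove Theorem \ref{t2}. Put $t=t(k)$ and $\lambda=\max\{\gamma(k),t+2k+1\}$, and suppose that $s>\lambda r$. We may assume that no $\ba_j$ is zero.

Choose a minimal family $\mathscr C$ of the columns $\ba_j$ subject to $|\mathscr C|>\lambda\rank\mathscr C$. Set the other variables equal to zero, discard dependent equations, and again write $r$ and $s$ for the numbers of equations and variables. Minimality shows that
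\begin{equation}\label{4.1}
\#\{j:\ba_j\notin E\}>\lambda\operatorname{codim}E\quad\text{for every proper subspace $E\subset\Q^r$}.
\end{equation}

\begin{lemma}\label{l4.1}
Subject to $(\ref{4.1})$, the system $(\ref{1.1})$ has for each $p$ a solution $\bz^{(p)}\in\Z_p^s$ in which no coordinate vanishes.
\end{lemma}

\begin{proof}
Take a solution $\bz\in\Q_p^s$ of maximal support, allowing $\bz=\mathbf 0$, and let $E$ be the span over $\Q_p$ of the columns in its support. Suppose that some coordinate vanishes. Then there is a non-zero $\by$, with support disjoint from that of $\bz$, for which $\sum\ba_jy_j^k\in E$. This is clear when $E=\Q_p^r$. Otherwise it follows from (\ref{4.1}) and the definition of $\gamma(k)$, on considering the system modulo $E$.

Write $\sum\ba_jy_j^k=\sum_{z_i\ne0}c_i\ba_i$. By multiplying $\by$ by a high power of $p$, we can make the $c_i$ so small that each $z_i^k-c_i$ is a non-zero $k$-th power in $\Q_p$. This gives a solution with larger support, a contradiction. We now clear denominators.
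\end{proof}

By (A), the columns contain $t+2k+1$ disjoint bases. Reserve $t$ of them, and let $K$ be the set of indices of all remaining columns. Put
\[
f_0(\theta)=\sum_{|x|\le X}e(\theta x^k),\qquad G(\balp)=\prod_{j\in K}f_0(\ba_j\cdot\balp),\qquad v(\beta)=\int_{-1}^1e(\beta x^k)\d x.
\]
Let $\kappa_0=1/(2r+4)$. The major arcs $\mathfrak M\subset\T^r$ consist of the points $\bxi+\bbet$, where $\bxi$ has order at most $X^{\kappa_0}$ and $|\bbet|\le X^{\kappa_0-k}$.

Suppose that, for every $\ba_j$ in one of the bases in $K$, the number $\ba_j\cdot\balp$ lies within $X^{\kappa_0/(2r)-k}$ of a rational with denominator at most $X^{\kappa_0/(2r)}$. Then $\balp\in\mathfrak M$ when $X$ is large. Hence Dirichlet's theorem and (B) provide a number $\sigma_0=\sigma_0(r,k)>0$ such that
\begin{equation}\label{4.2}
G(\balp)\ll X^{|K|-\sigma_0}\quad(\balp\notin\mathfrak M).
\end{equation}

For $\bn\in\Z^r$ and $\bw\in\R^r$, define
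\[
\mathfrak S(\bn)=\sum_{\bxi\in(\Q/\Z)^r}e(\bxi\cdot\bn)\prod_{j\in K}h(\ba_j\cdot\bxi),\qquad
\mathfrak J(\bw)=\int_{\R^r}e(\bbet\cdot\bw)\prod_{j\in K}v(\ba_j\cdot\bbet)\d\bbet.
\]
We have $h(b/q)\ll q^{-1/k}$ for $(b,q)=1$, and $v(\beta)\ll(1+|\beta|)^{-1/k}$ (see \cite[Theorems 4.2 and 7.3]{Vau}). H\"older's inequality, applied to $2k+1$ disjoint bases in $K$, therefore shows that both expressions converge absolutely. On $\mathfrak M$ one has
\[
f_0(\ba_j\cdot\balp)=Xh(\ba_j\cdot\bxi)v(X^k\ba_j\cdot\bbet)+O(X^{2\kappa_0}),
\]
and $\mathfrak M$ has measure $O(X^{(2r+1)\kappa_0-rk})$. Consequently, uniformly in $\bn$,
\begin{equation}\label{4.3}
\int_{\mathfrak M}G(\balp)e(\balp\cdot\bn)\d\balp=X^{|K|-rk}\bigl(\mathfrak S(\bn)\mathfrak J(\bn/X^k)+o(1)\bigr).
\end{equation}

The function $\mathfrak J$ is the continuous density of $-\sum_{j\in K}\ba_jx_j^k$ for $\bx\in[-1,1]^K$. Since $K$ contains two disjoint bases and $k$ is odd, this sum vanishes at an interior point with no zero coordinate. That zero is non-singular, so $\mathfrak J(\mathbf 0)>0$.

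Likewise $\mathfrak S(\bn)=\prod_p\chi_p(\bn)$, where $\chi_p$ is the continuous density on $\Z_p^r$ of the same sum. By absolute convergence, there is a $p_1$ such that $\prod_{p>p_1}\chi_p(\bn)\ge1/2$ for all $\bn$.

Fix $\eps<\sigma_0/r$, and take sets $\mathscr A(P)$ satisfying (\ref{1.2}). If $a$ is a large enough constant, then $\gg P$ elements of $\mathscr A(P)$ are free of $a$-th powers. By Lemma \ref{l4.1} and Hensel's lemma, $\chi_p$ is positive at $\sum_{j\notin K}\ba_j(p^az_j^{(p)})^k$. There is thus a constant $l$ such that
\begin{equation}\label{4.4}
\mathfrak S\Bigl(\sum_{j\notin K}\ba_jx_j^k\Bigr)\gg1
\end{equation}
whenever $x_j\equiv p^az_j^{(p)}\pmod{p^l}$ for all $j\notin K$ and $p\le p_1$.

Put $R=\prod_{p\le p_1}p^l$. There is a set $\mathscr A'$ of $\gg P$ elements of $\mathscr A(P)$, free of $a$-th powers and all in one class modulo $R$. If $y_0\in\mathscr A'$, then $p^az_j^{(p)}/y_0\in\Z_p$. Hence there are integers $n_j\in[1,R]$ such that $x_j=n_jy$ satisfies the above congruences for every $y\in\mathscr A'$. Take $P$ to be a sufficiently small constant multiple of $X$.

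The number of solutions of (\ref{1.1}) with $|x_j|\le X$ for $j\in K$, and $x_j\in n_j\mathscr A'$ for $j\notin K$, is
\[
\int_{\T^r}G(\balp)\prod_{j\notin K}\Bigl(\sum_{y\in\mathscr A'}e(n_j^ky^k\ba_j\cdot\balp)\Bigr)\d\balp.
\]
By expanding the product and using (\ref{4.3}) and (\ref{4.4}), we find that $\mathfrak M$ contributes $\gg X^{s-rk}$.

Since $t$ is even, (\ref{1.2}) remains valid for $\mathscr A'$. A non-singular integral matrix induces a measure-preserving map of $\T^r$, so H\"older's inequality over the $t$ reserved bases bounds the integral of the modulus of the product by $O(P^{r(t-k+\eps)})$. By (\ref{4.2}), the minor arcs therefore contribute $O(X^{s-rk+r\eps-\sigma_0})=o(X^{s-rk})$. The solutions counted are non-trivial, and Theorem \ref{t2} follows.

Theorem \ref{t1} is now immediate from Lemma \ref{l3.2} and (D), because $1/\log2>1$.

\section{Small solutions: preliminaries}
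We turn to Theorem \ref{t3}, and put
\[
c=\frac1{70k^2},\qquad\sigma=\frac1{20k^2},\qquad\delta=\frac1{4k},
\]
so that $3c<\sigma$ and $19c<\delta$. Suppose that the theorem fails. Then there is a sequence of pairs $(\Lambda,X)$, with $X\to\infty$, $r$ fixed and
\begin{equation}\label{5.1}
D\le X^{s/(100k^2)-kr},
\end{equation}
such that no $\bx$ with $0<|\bx|\le X$ has $\bx^k\in\Lambda$. We work along this sequence and pass to subsequences freely. Factors $X^{o(1)}$ are uniform in all other parameters. A quantity is \emph{negligible} if it is $O_A(X^{-A})$ for every $A$.

Let $\psi$ be the multiple of $\exp(-1/(1-4x^2))$ on $(-\frac12,\frac12)$ that has integral $1$, extended by zero, and put $\omega=\psi*\psi$. Then $\omega$ is smooth, even, non-negative and supported in $[-1,1]$, and
\[
0\le\widehat\omega(x)\ll\exp(-c_0|x|^{1/2})
\]
for some $c_0>0$. For $Y\ge1$, define
\[
V(\theta;Y)=Y^{-k}\sum_{w\in\Z}\omega(w/Y^k)e(\theta w)=\sum_{n\in\Z}\widehat\omega(Y^k(\theta+n)).
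\]
Thus $V\ge0$, and $V\gg1$ when $Y^k\|\theta\|$ is small. Also, $V$ decays exponentially in $(Y^k\|\theta\|)^{1/2}$. In particular, $V$ is negligible when $\|\theta\|>LY^{-k}$, where $L=(\log X)^3$. The first expression for $V$ shows that
\begin{equation}\label{5.2}
\sum_{u^k\xi=0}V(\theta-\xi;Y)=V(u^k\theta;Y/u)\quad(1\le u\le Y).
\end{equation}

Let $I\subseteq\{1,\ldots,s\}$, and let $\Gamma$ be a closed subgroup of $\T^I$. For $\bu\in\N^I$, $Y_i\ge1$ and $T>0$, put
\[
B_T(\bu;\bY)=\{\btet\in\Gamma:\|u_i^k\theta_i\|\le T(u_i/Y_i)^k\ (i\in I)\}
\]
and $W(\bu;\bY)=\mes B_1(\bu;\bY)$. When $T\ge1$ and $u_i\ge Y_i$, the condition with index $i$ is vacuous.

\begin{lemma}\label{l5.1}
When $T\ge1$ and $T'>0$, one has $\mes B_{TT'}\le(3T)^s\mes B_{T'}$. If $u_i\ge Y_i$ for $i\in J$, and $u_i\le Y_i$ for $i\notin J$, then
\[
\int_\Gamma\prod_{i\notin J}V(u_i^k\theta_i;Y_i/u_i)\d\btet\asymp W(\bu;\bY).
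\]
\end{lemma}

\begin{proof}
Cut the range permitted for each $u_i^k\theta_i$ into at most $3T$ intervals of length at most $T'(u_i/Y_i)^k$. Each resulting piece of $B_{TT'}$ lies in a translate of $B_{T'}$, which proves the first assertion. The second follows from the first and the bounds for $V$, by a dyadic dissection in $T$.
\end{proof}

We next transfer the local measures to the integers. Let $\mathscr R$ be a set of $o(\log X)$ primes, to be chosen in \S6. For $p\in\mathscr R$ and $\rho=\rho_p$, the density of $\nu_{p,\rho}$ at a point of valuation $j$ is $(1-\rho)(\rho p)^j/(1-1/p)$. This is non-decreasing in $j$, by (\ref{2.1}). Hence $\nu_{p,\rho}$ is a mixture of the uniform distributions on the sets $p^j\Z_p$, with weights $\pi_p(j)$ that sum to $1$ and satisfy $0\le\pi_p(j)\le\rho_p^j$.

Put $\pi(m)=\prod_{p\in\mathscr R}\pi_p(v_p(m))$ when all prime factors of $m$ lie in $\mathscr R$, and $\pi(m)=0$ otherwise. Then $\sum\pi(m)=1$ and $\pi(m)\le m^{-\delta}$. Define
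\[
g(\xi)=\sum_m\pi(m)h(m^k\xi)=\prod_{p\in\mathscr R}g_{p,\rho_p}(\xi_p)\prod_{p\notin\mathscr R}g_{p,1/p}(\xi_p).
\]
By Lemma \ref{l2.1} and (\ref{2.1}), we have $g(\xi)\ge0$ when the order of $\xi$ is composed of primes in $\mathscr R$. In all cases,
\begin{equation}\label{5.3}
|g(\xi)|\le1\quad\text{and}\quad g(\xi)\ll\Ht\xi^{\eps-\delta}.
\end{equation}
Our generating functions are
\[
f(\theta;Z)=kZ^{-k}\sum_{y\in\Z}y^{k-1}\omega(y^k/Z^k)e(\theta y^k),\qquad F(\theta;Y)=\sum_m\pi(m)f(m^k\theta;Y/m).
\]
One has $f\ll1$ for all $Z>0$. Moreover, $F(\theta;Y)$ is a combination of the terms $e(\theta x^k)$ with $0<|x|\le Y$, and its coefficients are non-negative.

\begin{lemma}\label{l5.2}
Uniformly for $\theta\in\T$ and $X^{1/5}\le Y\le X$, one has
\[
F(\theta;Y)=\sum_{\Ht\xi\le Y^{1/(2k)}}g(\xi)V(\theta-\xi;Y)+O(Y^{-\sigma}).
\]
\end{lemma}

\begin{proof}
Let $\mathscr Q$ be the set of $\xi\in\Q/\Z$ with denominator at most $Y^{1/2}$. These points are $Y^{-1}$-spaced, so $\sum_{\xi\in\mathscr Q}V(\theta-\xi;Y)\ll1$. Let $m\le Y^{1/(4k)}$ and $Z=Y/m$. We claim that
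\begin{equation}\label{5.4}
f(m^k\theta;Z)=\sum_{\xi\in\mathscr Q}h(m^k\xi)V(\theta-\xi;Y)+O(Y^{-\sigma}).
\end{equation}

Suppose first that $\theta=\xi+\beta$, with $\xi\in\mathscr Q$ and $|\beta|\le Y^{1/4-k}$. Sort $y$ into classes modulo the denominator of $\xi$, and compare each sum with an integral. This gives
\[
f(m^k\theta;Z)=h(m^k\xi)\widehat\omega(Y^k\beta)+O(Y^{3/4}/Z).
\]
The error is $O(Y^{-1/6})$, and the other points of $\mathscr Q$ make a negligible contribution to (\ref{5.4}).

If $\theta$ is not of this form, then the whole sum in (\ref{5.4}) is negligible. Choose coprime $b$ and $q$ with $q\le Z^kY^{-1/4}$ and $|qm^k\theta-b|\le Y^{1/4}Z^{-k}$. Were $q\le Y^{1/4}$, the point $b/(qm^k)$ would place us in the first case. So $q>Y^{1/4}$, and (B) with partial summation gives $f(m^k\theta;Z)\ll Y^{-1/(4k^2)}$. This proves (\ref{5.4}).

We now average with the weights $\pi(m)$. For $m>Y^{1/(4k)}$, the left hand side and the sum in (\ref{5.4}) are both $O(1)$. By Rankin's trick,
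\[
\sum_{m>Y^{1/(4k)}}\pi(m)\le Y^{-1/(18k^2)}\prod_{p\in\mathscr R}(1-p^{-\delta/9})^{-1}\ll Y^{-\sigma}.
\]
Finally, every $\xi$ with $\Ht\xi\le Y^{1/(2k)}$ lies in $\mathscr Q$. By (\ref{5.3}), the other points of $\mathscr Q$ contribute $O(Y^{\eps-1/(8k^2)})$.
\end{proof}

\section{An extremal lattice}
Let $\Gamma\subseteq\T^s$ be the annihilator of $\Lambda$. For each $I\subseteq\{1,\ldots,s\}$ and each choice of integers $m_i\in[1,X]$ $(i\in I)$, put $X_i=X/m_i$ and
\[
\Phi=\mes\{\btet\in\Gamma:\|m_i^k\theta_i\|\le X_i^{-k}\ (i\in I)\}\prod_{i\in I}(X_iX^{-1/4})^c.
\]
The empty set gives $\Phi=1$. When $I=\{1,\ldots,s\}$ and every $m_i=1$, Lemma \ref{l5.1} and orthogonality show that the measure here is
\[
\gg X^{-ks}\sum_{\bw\in\Lambda}\prod_{i=1}^s\omega(w_i/X^k)\gg X^{-kr}D^{-1}.
\]
The last step is van der Corput's extension of Minkowski's theorem, applied to a ball in the span of $\Lambda$. Since $3c/4>1/(100k^2)$, it follows from (\ref{5.1}) that $\Phi\to\infty$ for this choice.

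Now choose $I$ and the $m_i$ so that $\Phi$ is maximal. Then $I$ is non-empty, and we may suppose it fixed. Also $X_i\ge X^{1/4}$ for each $i\in I$, since otherwise the removal of $i$ would increase $\Phi$.

Let $\Lambda_1$ consist of the $\bw\in\Z^I$ for which $(m_i^kw_i)_{i\in I}$, extended by zeros, lies in $\Lambda$. Its annihilator $\Gamma_1$ is the image of $\Gamma$ under $\btet\mapsto(m_i^k\theta_i)_{i\in I}$. Henceforth $B_T$ and $W$ refer to $\Gamma_1$. For every $\bu\in\N^I$, we have
\begin{equation}\label{6.1}
W(\bu;\bX)\le W(\mathbf 1;\bX)\prod_{i\in I}u_i^c.
\end{equation}
To see this, compare our choice with that obtained by replacing $m_i$ by $m_iu_i$ when $u_i\le X_i$, and by removing $i$ when $u_i>X_i$.

We next shrink the box slightly. Let $\mu_1\le\ldots\le\mu_n$ be the successive minima of $\Lambda_1$ with respect to the box $|w_i|\le X_i^k$, and put $\mu_{n+1}=\infty$. We may suppose that $n$ is fixed and that each $\log\mu_j/\log X$ has a limit in $[-k,\infty]$. Let $d$ be the number of negative limits. Let $E$ be the real span of $d$ independent lattice vectors attaining $\mu_1,\ldots,\mu_d$. Put
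\[
\Lambda_0=\Lambda_1\cap E\quad\text{and}\quad Y_i=X_i\bigl(\tfrac12\min\{1,\mu_{d+1}\}\bigr)^{1/k}.
\]
Then $Y_i=X_iX^{-o(1)}$, and for some fixed $\kappa\in(0,1/5]$ we have the following two properties.
\begin{enumerate}
\item[(i)] Every $\bw\in\Lambda_1$ with $|w_i|\le Y_i^k$ $(i\in I)$ lies in $\Lambda_0$.
\item[(ii)] The lattice $\Lambda_0$ is generated by vectors with $|w_i|\le X^{-\kappa}Y_i^k$ $(i\in I)$.
\end{enumerate}
For (ii), use the $d$ minimal vectors and the lattice points in the parallelepiped that they span. Let $\Gamma_0\subseteq\T^I$ be the annihilator of $\Lambda_0$.

Write $W_0=W(\mathbf 1;\bY)$. Lemma \ref{l5.1} shows that $W_0\gg X^{-ks}$, and together with (\ref{6.1}) it gives
\begin{equation}\label{6.2}
W(\bu;\bY)\le X^{o(1)}W_0\prod_{i\in I}u_i^c.
\end{equation}
For $J\subseteq I$ and $\bxi\in\T^{I\setminus J}$, define
\[
\mathscr I_J(\bxi)=\int_{\Gamma_1}\prod_{i\notin J}V(\theta_i-\xi_i;Y_i)\d\btet\ge0.
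\]
Use (\ref{5.2}) and Lemma \ref{l5.1}, and apply (\ref{6.2}) with $u_i=\lceil Y_i\rceil$ for $i\in J$. Whenever $u_i\le Y_i$ $(i\notin J)$, we obtain
\begin{equation}\label{6.3}
\sum_{\substack{\bxi\\u_i^k\xi_i=0\ (i\notin J)}}\mathscr I_J(\bxi)\le X^{o(1)}W_0\prod_{i\notin J}u_i^c\prod_{i\in J}Y_i^c.
\end{equation}
On the other hand, orthogonality gives
\[
\mathscr I_\emptyset(\bxi)=\sum_{\bw\in\Lambda_1}e(-\bxi\cdot\bw)\prod_{i\in I}Y_i^{-k}\omega(w_i/Y_i^k).
\]
Hence, by (i) and Lemma \ref{l5.1},
\begin{equation}\label{6.4}
\mathscr I_\emptyset(\bxi)=\mathscr I_\emptyset(\mathbf 0)\gg W_0\quad(\bxi\in\Gamma_0).
\end{equation}

\begin{lemma}\label{l6.1}
Let $r_0=|I|-d$. There are disjoint sets $S_1,\ldots,S_{4k}\subseteq I$, each with $r_0$ elements, and a natural number $N\le X^{O(1)}$, with the following property. If $\bxi\in\Gamma_0$ vanishes on one of the sets $S_l$, then $N\bxi=\mathbf 0$.
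\end{lemma}

\begin{proof}
For $J\subseteq I$, let $d(J)$ be the dimension of the space of vectors in $E^\perp$ supported in $J$. This space is rational, and its image in $\T^I$ is a subtorus of $\Gamma_0$. With $u=\lfloor X^{1/5}\rfloor$, the subtorus contains $u^{kd(J)}$ points annihilated by $u^k$. Apply (\ref{6.3}) with no index omitted, taking $u_i=u$ on $J$ and $u_i=1$ elsewhere. In view of (\ref{6.4}), we obtain $u^{kd(J)}\le X^{o(1)}u^{c|J|}$. So $|J|\ge4kd(J)$ for large $X$.

By (A), the coordinate functionals on $E^\perp$ therefore contain $4k$ disjoint bases $S_l$. The projection of $E$ to $\R^{I\setminus S_l}$ is an isomorphism. By (ii), the image of $\Lambda_0$ has index $N_l\le X^{O(1)}$ in $\Z^{I\setminus S_l}$. A point of $\Gamma_0$ that vanishes on $S_l$ annihilates this image, and is thus annihilated by $N_l$. Take $N=N_1\cdots N_{4k}$.
\end{proof}

We now let $\mathscr R$ consist of the prime divisors of $N$ and the primes up to a large constant $p_0=p_0(k,s)$. This set has $O(\log X/\log\log X)$ elements, as required in \S5. Put
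\[
\mathscr N=\int_{\Gamma_1}\prod_{i\in I}F(\theta_i;Y_i)\d\btet.
\]
This is a weighted count of the $\by\in\Z^I$ with $0<|y_i|\le Y_i$ and $\by^k\in\Lambda_1$. Any such $\by$ gives a vector $\bx$, with $x_i=m_iy_i$ on $I$ and $x_i=0$ elsewhere, that contradicts our hypothesis. It therefore suffices to prove that $\mathscr N>0$.

\section{Arcs of large height}
The bound (\ref{6.3}) controls one vector of denominators at a time, and the decay in (\ref{5.3}) is too slow to permit summation over all such vectors. We show that only few of them occur.

\begin{lemma}\label{l7.1}
Let $j\in\N$, and let $\Xi$ be a non-empty subset of an abelian group whose elements have distinct finite orders, all at most $Z$. Let $\Delta$ be the maximum of the divisor function on $[1,Z^j]$. Then there are at least $(|\Xi|/\Delta^3)^j$ distinct sums of $j$ elements of $\Xi$.
\end{lemma}

\begin{proof}
Let $\xi_1,\ldots,\xi_j$ be independent and uniform in $\Xi$, with sum $S$, and write $\mathrm H$ for Shannon entropy. Put $A=\ord\xi_1$, $B=\prod_{i\ge2}\ord\xi_i$ and $G=(A,B)$. The element $BS=B\xi_1$ has order $A/G$, so $A/G$ divides $\ord S$. Hence $\mathrm H(A/G\mid S)\le\log\Delta$.

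Since $A$ and $B$ are independent, the mutual information of $G$ and $A$ is at most $\mathrm H(G\mid B)$. Consequently
\[
\mathrm H(G)\le\mathrm H(G\mid A)+\mathrm H(G\mid B)\le2\log\Delta.
\]
As $A$ determines $\xi_1$, we infer that $\mathrm H(\xi_1\mid S)\le3\log\Delta$. By symmetry,
\[
j\log|\Xi|\le\mathrm H(S)+\sum_{i=1}^j\mathrm H(\xi_i\mid S)\le\mathrm H(S)+3j\log\Delta,
\]
and the lemma follows.
\end{proof}

Fix $J\subseteq I$. We call $\bxi\in(\Q/\Z)^{I\setminus J}$ \emph{visible} if there is a $\btet\in\Gamma_1$ with
\[
\|\theta_i-\xi_i\|\le LY_i^{-k}\quad(i\notin J),
\]
and we call $\btet$ a \emph{witness} for $\bxi$. If $\bxi$ is not visible, then $\mathscr I_J(\bxi)$ is negligible.

\begin{lemma}\label{l7.2}
Let $1\le U_i\le Y_i^{1/(2k)}$ for $i\notin J$. As $\bxi$ runs over the visible points with $U_i\le\Ht{\xi_i}<2U_i$, the number of values taken by the vector $(\Ht{\xi_i})_{i\notin J}$ is at most
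\[
X^{o(1)}\prod_{i\notin J}U_i^{18c}\prod_{i\in J}Y_i^{2c}.
\]
\end{lemma}

\begin{proof}
Fix a large integer $M$. For $2\le l\le M$, let $C_l$ be the set of $i\notin J$ with
\[
Y_i^{2^{-l-1}}<U_i\le Y_i^{2^{-l}},
\]
and let $C_{M+1}$ consist of the remaining $i\notin J$. We choose the values $u_i=\Ht{\xi_i}$ on $C_{M+1},C_M,\ldots,C_2$ in turn. There are $O(X^{s2^{-M}})$ choices on $C_{M+1}$.

Suppose that the values are fixed on $C^+=C_{l+1}\cup\ldots\cup C_{M+1}$, and let $n_l$ be the number of possibilities on $C_l$. Put $C^-=J\cup C_2\cup\ldots\cup C_l$ and $j=2^{l-2}$. For $i\in C_l$, the number $\Ht{\xi_i}$ divides the order of the restriction of $\bxi$ to $C_l$, and this order is at most $X^{O(1)}$. By the divisor bound, we can select at least $n_lX^{-o(1)}$ visible points, with the prescribed values on $C^+$, whose restrictions to $C_l$ have distinct orders. Lemma \ref{l7.1} provides at least $n_l^jX^{-o(1)}$ distinct sums of $j$ of these restrictions. To each sum attach the sum $\btet\in\Gamma_1$ of $j$ corresponding witnesses.

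Two distinct sums differ in some coordinate $i\in C_l$ by a non-zero rational whose denominator is at most $(2U_i)^{2jk}\ll Y_i^{k/2}$. The attached points therefore differ in that coordinate by more than $2Y_i^{-k}$. It follows that the translates $\btet+B_1(\mathbf 1;\bY)$ are disjoint.

On the other hand, every point $\btet'$ of one of these translates satisfies
\[
\|u_i^k\theta_i'\|\le(jL+1)(u_i/Y_i)^k\quad(i\in C^+).
\]
So the translates lie in $B_{jL+1}(\bu;\bY)$, where we take $u_i=\lceil Y_i\rceil$ on $C^-$. Comparing measures by means of Lemma \ref{l5.1} and (\ref{6.2}), we obtain
\[
n_l\le X^{o(1)}\Bigl(\prod_{i\in C^+}U_i\prod_{i\in C^-}Y_i\Bigr)^{2^{2-l}c}.
\]

Multiply these bounds for $2\le l\le M$. Since $\sum_{l\ge2}2^{2-l}=2$, each $U_i$, and each $Y_i$ with $i\in J$, acquires an exponent at most $2c$. When $i\in C_m$ with $m\le M$, the factor $Y_i$ occurs only for $l\ge m$, and contributes at most $Y_i^{2^{3-m}c}\le U_i^{16c}$. The lemma follows because $M$ is arbitrary.
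\end{proof}

Put $Q=X^{\kappa/(2ks)}$. Then $Q\le Y_i^{1/(2k)}$ for all $i\in I$ when $X$ is large.

\begin{lemma}\label{l7.3}
One has
\[
\mathscr N=\sum_{\substack{\bxi\in(\Q/\Z)^I\\\Ht{\xi_i}\le Q\ (i\in I)}}\mathscr I_\emptyset(\bxi)\prod_{i\in I}g(\xi_i)+o(W_0).
\]
\end{lemma}

\begin{proof}
Insert Lemma \ref{l5.2} into the definition of $\mathscr N$ and expand. The term in which the error is chosen precisely for the indices in $J$ is
\[
\ll\prod_{i\in J}Y_i^{-\sigma}\sum_{\bxi}\mathscr I_J(\bxi)\prod_{i\notin J}|g(\xi_i)|,
\]
where $\Ht{\xi_i}\le Y_i^{1/(2k)}$ for $i\notin J$. There are at most $X^{O(1)}$ such points, so those that are not visible make a negligible contribution.

Dissect the others into ranges $U_i\le\Ht{\xi_i}<2U_i$, where the $U_i$ are powers of $2$. By Lemma \ref{l7.2}, (\ref{6.3}) and (\ref{5.3}), each of the $O((\log X)^s)$ ranges contributes at most
\[
X^{o(1)}W_0\prod_{i\notin J}U_i^{19c-\delta}\prod_{i\in J}Y_i^{3c-\sigma}.
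\]
Both exponents are negative. We therefore save a fixed power of $X$ when $J$ is non-empty, and also when some $U_i$ exceeds $Q/2$. The remaining terms are those in the statement of the lemma.
\end{proof}

\section{Arcs of small height}
Suppose that $\bxi\in(\Q/\Z)^I$ is visible, with witness $\btet$, and that $\Ht{\xi_i}\le Q$ for all $i$. If $\bw$ is one of the generators in (ii), then $\btet\cdot\bw=0$ in $\T$, and so
\[
\|\bxi\cdot\bw\|\le sLX^{-\kappa}.
\]
But $\bxi\cdot\bw$ has denominator at most $Q^{ks}=X^{\kappa/2}$, so it vanishes. Thus $\bxi\in\Gamma_0$. It now follows from Lemma \ref{l7.3} and (\ref{6.4}) that
\begin{equation}\label{8.1}
\mathscr N=\mathfrak S_0\,\mathscr I_\emptyset(\mathbf 0)+o(W_0),\quad\text{where}\quad
\mathfrak S_0=\sum_{\substack{\bxi\in\Gamma_0\cap(\Q/\Z)^I\\\Ht{\xi_i}\le Q\ (i\in I)}}\ \prod_{i\in I}g(\xi_i).
\end{equation}

\begin{lemma}\label{l8.1}
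If $p_0$ is large enough, then $\mathfrak S_0\ge1/2$.
\end{lemma}

\begin{proof}
Let $p\notin\mathscr R$. By Lemma \ref{l6.1}, a point of $\Gamma_0$ whose order is a power of $p$ is determined by its restriction to any one of the sets $S_l$. By H\"older's inequality, the sum of $\prod_i|g(\xi_i)|$ over these points is therefore at most
\[
\Bigl(\sum_{\zeta\in\Q_p/\Z_p}|g(\zeta)|^{4k}\Bigr)^{r_0}\le\Bigl(1+\sum_{v\ge1}p^{kv}\bigl(2(2k/\sqrt p)^v\bigr)^{4k}\Bigr)^{r_0}=1+O(p^{-k}).
\]
Here we have used Lemma \ref{l2.1}. On taking the product over $p\notin\mathscr R$, we find for large $p_0$ that
\begin{equation}\label{8.2}
\sum_{\bxi''\ne\mathbf 0}\ \prod_{i\in I}|g(\xi_i'')|\le1/2,
\end{equation}
where $\bxi''$ runs over the points of $\Gamma_0$ whose order is finite and has no prime factor in $\mathscr R$.

Every point counted in $\mathfrak S_0$ has a unique decomposition $\bxi=\bxi'+\bxi''$ in $\Gamma_0$, where the order of $\bxi'$ is composed of primes in $\mathscr R$ and $\bxi''$ is as above. One has
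\[
g(\xi_i)=g(\xi_i')g(\xi_i''),\qquad\Ht{\xi_i}=\Ht{\xi_i'}\Ht{\xi_i''},\qquad g(\xi_i')\ge0.
\]
For each $\bxi'$ that occurs, the inner sum over $\bxi''$ includes $\bxi''=\mathbf 0$, and so is at least $1/2$ by (\ref{8.2}). The total is thus at least the contribution of $\bxi'=\mathbf 0$, which is at least $1/2$.
\end{proof}

By (\ref{8.1}), (\ref{6.4}) and Lemma \ref{l8.1}, we have $\mathscr N\gg W_0>0$ for large $X$. This is the contradiction sought at the end of \S6. The proof of Theorem \ref{t3}, and with it that of Theorem \ref{t4}, is complete.

\section{Further applications}
Chow and Dietmann \cite{CD} have recently obtained a linear bound in Waring's problem. Davidson \cite[\S6]{Dav}, in a preprint building on their work, establishes (\ref{1.2}) for $k\ge21$ with an even $t$ satisfying $t+1<6.873k$. None of the theorems above depends on these results. When Davidson's estimate is inserted into Theorem \ref{t2}, it yields
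\[
\phi(r,k)\le r\max\{\gamma(k),9k\}+1\quad(k\ge21).
\]
The form $\sum_{i=0}^{k-1}p^ix_i^k$ shows that $\gamma(k)\ge k$. So for each odd $k\ge21$, the number of variables needed per equation over $\Q$ exceeds its local counterpart by at most a bounded factor. In combination with Lemma \ref{l3.2}, the same bound shows that $s>rk^2$ suffices over $\Q$ for all odd $k\ge23$.

The case of full rank in Theorem \ref{t3} applies to congruences. The solutions of $r$ linear congruences modulo $q$ form a lattice of index at most $q^r$. Hence, for every modulus $q$, any $r$ additive congruences of odd degree $k$ in $s$ variables have a solution with
\[
0<|\bx|\ll_{k,s}q^{100k^2r/s}.
\]

Finally, let $F_1,\ldots,F_r$ be additive forms of odd degree $k$ in $s>200k^3r$ variables, with real coefficients of modulus at most $1$, and let $X$ be large. Take $H$ to be a small constant multiple of $X^{s/(100k^2r)-k}$, and round the coefficients of $HF_i$ to integers. Theorem \ref{t3} supplies a common zero $\bx$ of the resulting forms with $0<|\bx|\le X$. For this vector,
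\[
\max_{1\le i\le r}|F_i(\bx)|\ll X^k/H\ll X^{2k-s/(100k^2r)}.
\]
For additive forms, the exponent in Schmidt's theorem \cite{Sch2} may therefore be taken to grow linearly with $s/r$.

\begin{thebibliography}{99}
\bibitem{Bak} R. C. Baker, \emph{Diophantine inequalities}, Oxford University Press, Oxford, 1986.
\bibitem{Bir} B. J. Birch, \emph{Small zeros of diagonal forms of odd degree in many variables}, Proc. London Math. Soc. (3) \textbf{21} (1970), 12--18.
\bibitem{BM} T. F. Bloom and J. Maynard, \emph{A new upper bound for sets with no square differences}, Compos. Math. \textbf{158} (2022), 1777--1798.
\bibitem{Bou} J. Bourgain, \emph{On the Vinogradov mean value}, Proc. Steklov Inst. Math. \textbf{296} (2017), 30--40.
\bibitem{BDG} J. Bourgain, C. Demeter and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. (2) \textbf{184} (2016), 633--682.
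\bibitem{BGK} J. Bourgain, A. A. Glibichuk and S. V. Konyagin, \emph{Estimates for the number of sums and products and for exponential sums in fields of prime order}, J. London Math. Soc. (2) \textbf{73} (2006), 380--398.
\bibitem{BC} J. Br\"udern and R. J. Cook, \emph{On simultaneous diagonal equations and inequalities}, Acta Arith. \textbf{62} (1992), 125--149.
\bibitem{BD} J. Br\"udern and R. Dietmann, \emph{Random Diophantine equations, I}, Adv. Math. \textbf{256} (2014), 18--45.
\bibitem{BW} J. Br\"udern and T. D. Wooley, \emph{On Waring's problem for larger powers}, J. Reine Angew. Math. \textbf{805} (2023), 115--142.
\bibitem{CD} S. Chow and R. Dietmann, \emph{A linear bound in Waring's problem}, arXiv:2611.29821.
\bibitem{CS} S. Chowla and G. Shimura, \emph{On the representation of zero by a linear combination of $k$-th powers}, Norske Vid. Selsk. Forh. (Trondheim) \textbf{36} (1963), 169--176.
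\bibitem{DL} H. Davenport and D. J. Lewis, \emph{Simultaneous equations of additive type}, Philos. Trans. Roy. Soc. London Ser. A \textbf{264} (1969), 557--595.
\bibitem{Dav} M. Davidson, \emph{Linear bounds and restricted moments in Waring's problem}, arXiv:2611.38306.
\bibitem{Edm} J. Edmonds, \emph{Lehman's switching game and a theorem of Tutte and Nash-Williams}, J. Res. Nat. Bur. Standards Sect. B \textbf{69B} (1965), 73--77.
\bibitem{KM} T. Kamae and M. Mend\`es France, \emph{Van der Corput's difference theorem}, Israel J. Math. \textbf{31} (1978), 335--342.
\bibitem{LPW} L. Low, J. Pitman and A. Wolff, \emph{Simultaneous diagonal congruences}, J. Number Theory \textbf{29} (1988), 31--59.
\bibitem{Sch1} W. M. Schmidt, \emph{Small zeros of additive forms in many variables, II}, Acta Math. \textbf{143} (1979), 219--232.
\bibitem{Sch2} W. M. Schmidt, \emph{Diophantine inequalities for forms of odd degree}, Adv. Math. \textbf{38} (1980), 128--151.
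\bibitem{Tie} A. Tiet\"av\"ainen, \emph{On a problem of Chowla and Shimura}, J. Number Theory \textbf{3} (1971), 247--252.
\bibitem{Vau} R. C. Vaughan, \emph{The Hardy--Littlewood method}, 2nd edition, Cambridge University Press, Cambridge, 1997.
\end{thebibliography}
\end{document}
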